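\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Alb}{\mathrm{Alb}}
\newcommand{\act}{\mathrm{act}}
\newcommand{\pr}{\mathrm{pr}}
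\DeclareMathOperator{\codim}{codim}

\begin{document}
\title[Invariant cycles and Hitchin systems]{Invariant cycles and the motivic decomposition for Hitchin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Maulik--Shen--Yin that the $\mathrm{GL}_n$ Hitchin system satisfies the motivic decomposition conjecture of Corti--Hanamura. The proof works for any $\delta$-regular weak abelian fibration between nonsingular quasi-projective varieties, and gives the following. (a) A relative self-correspondence of degree zero which kills perverse cohomology is nilpotent. (b) The motivic decomposition can be refined according to supports. (c) The relative Lefschetz standard conjecture holds.

The main point is that the refined self-intersection of a fiber is invariant under the group acting on the fiber. By a dimension count it is then algebraically equivalent to a linear combination of closed orbits, and these are abelian varieties.
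\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The decomposition theorem \cite{BBD} has been the basic tool for the cohomology of Hitchin systems since Ng\^o's work on the fundamental lemma \cite{Ngo}. A conjecture of Corti and Hanamura \cite{CH} says that its summands are always cut out by algebraic cycles, which are orthogonal projectors modulo rational equivalence. Maulik, Shen, and Yin \cite{MSY2} proved this for the Hitchin system by constructing Fourier projectors on a parabolic moduli space and transporting them through a degeneration and a Springer correspondence.

Our aim is to prove their theorem directly on the Hitchin moduli space. The only structure we use is the action of the Jacobians of the spectral curves. Smooth, reducible, and non-reduced spectral curves are all treated by the same argument, and the supports of the decomposition theorem do not have to be known.

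\subsection{Hitchin systems}

The ground field is $\BC$ unless another is named, and Chow groups have $\BQ$-coefficients. Varieties are equidimensional but may be disconnected.

Fix a connected nonsingular projective curve $\Sigma$ of genus $g\geq 2$ and coprime integers $n\geq 1$ and $d$. Stable Higgs bundles of rank $n$ and degree $d$ on $\Sigma$ form a nonsingular variety $M_{n,d}$, and the characteristic polynomial defines the Hitchin system
\[
f: M_{n,d}\to B=\bigoplus_{i=1}^n H^0(\Sigma,\omega_\Sigma^{\otimes i}).
\]
Let $d_f$ be its relative dimension, so that $\dim B=\dim M_{n,d}-d_f$. The decomposition theorem gives a non-canonical isomorphism
\begin{equation}\label{DT}
Rf_*\BQ[\dim B]\simeq\bigoplus_{i=0}^{2d_f}\CH^i[-i],\qquad \CH^i:={}^{\mathfrak p}\CH^i\left(Rf_*\BQ[\dim B]\right),
\end{equation}
in which the perverse sheaves $\CH^i$ are semisimple. The result we reprove is \cite[Theorem~0.1]{MSY2}.

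\begin{thm}[Motivic decomposition]\label{thm1}
There are classes $\Fr_0,\dots,\Fr_{2d_f}$ in the Chow group of $M_{n,d}\times_BM_{n,d}$ which, as relative correspondences, satisfy
\[
[\Delta_{M_{n,d}/B}]=\sum_{i=0}^{2d_f}\Fr_i,\qquad \Fr_i\circ\Fr_i=\Fr_i,\qquad \Fr_i\circ\Fr_j=0\quad (i\neq j),
\]
and which induce a decomposition \eqref{DT}: the image of $\Fr_i$ on $Rf_*\BQ[\dim B]$ is $\CH^i[-i]$.
\end{thm}

\subsection{Nilpotence and supports}

We work in the following setting, which is that of Ng\^o's $\delta$-regular weak abelian fibrations \cite[Section 7.1]{Ngo} without the polarizability condition.

\begin{defn}\label{def}
Let $f:X\to B$ be a flat projective morphism of relative dimension $d_f$ between irreducible nonsingular quasi-projective varieties. We call $f$ a \emph{$\delta$-regular fibration} if a smooth separated commutative group scheme $P\to B$ of finite type with connected fibers acts on $X$ over $B$ so that:
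\begin{enumerate}
\item[(a)] the stabilizer of every geometric point of $X$ is affine;
\item[(b)] for every irreducible closed $Z\subset B$, the maximal abelian variety quotient of the geometric generic fiber of $P|_Z$ has dimension at least $d_f-\codim Z$.
\end{enumerate}
\end{defn}

The Hitchin system is known to be such a fibration; see Proposition \ref{prop:hitchin}. For any $\delta$-regular fibration we define $\CH^i$ as in \eqref{DT} and write
\[
\CH^i=\bigoplus_Z\CH^i_Z,
\]
where $Z\subset B$ is irreducible and closed, and $\CH^i_Z$ is the sum of the simple summands with support $Z$. We call $Z$ a \emph{support} if some $\CH^i_Z$ is nonzero. Theorem \ref{thm1} follows from a stronger statement, which is better suited to induction.

\begin{thm}[Nilpotence and refined decomposition]\label{thm2}
Let $f:X\to B$ be a $\delta$-regular fibration, and let $R=\Chow_{\dim X}(X\times_BX)$ be its ring of relative correspondences of degree~$0$.
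\begin{enumerate}
\item[(a)] An element of $R$ which acts as zero on all the $\CH^i$ is nilpotent.
\item[(b)] There are orthogonal projectors $\Fr_{i,Z}\in R$, indexed by $0\leq i\leq 2d_f$ and the supports $Z$, with sum $[\Delta_{X/B}]$, such that the image of $\Fr_{i,Z}$ on $Rf_*\BQ_X[\dim B]$ is $\CH^i_Z[-i]$.
\end{enumerate}
\end{thm}

Changing one formula in the proof gives the following, which for the Hitchin system is \cite[Theorem 0.2]{MSY2}.

\begin{thm}[Relative Lefschetz]\label{thm3}
Let $f:X\to B$ be a $\delta$-regular fibration, let $\sigma$ be a relatively ample divisor class, and let $i>0$. Then a cycle on $X\times_BX$ induces the inverse of the relative hard Lefschetz isomorphism $\sigma^i:\CH^{d_f-i}\to\CH^{d_f+i}$.
\end{thm}

\begin{rmk}
We comment on the scope of these results.
\begin{enumerate}
\item[(a)] Theorem \ref{thm2} answers \cite[Question 5.3]{MSY2}, which asks for a refinement of the motivic decomposition by supports; see Section \ref{sec:unique}.
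\item[(b)] Our projectors are obtained by lifting idempotents, so they are less explicit than the Fourier projectors. We do not reprove the results of \cite{MSY2} on Chern classes and on $\chi$-independence.
\end{enumerate}
\end{rmk}

\subsection{Background and relations to other work}

\subsubsection{Fourier transforms}
The only earlier proof of Theorem \ref{thm1} that we know is that of \cite{MSY2}; see \cite{MSY3} for a recent survey of the method. It starts from the case of integral locally planar curves \cite{MSY1}, which rests on Arinkin's autoduality theorem \cite{Ar}, a vanishing theorem for components of the Fourier transform, and Ng\^o's support theorem. It then reaches the whole Hitchin base by means of parabolic Higgs bundles, nearby cycles, and Springer theory. None of these is used here. Besides the decomposition theorem, resolution of singularities, and standard facts on cycles and algebraic groups, we use the four classical results listed in Section \ref{sec:classical}.

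\subsubsection{Intersection forms and nilpotence}
The closest model for our argument is the work of de Cataldo and Migliorini. They constructed the projectors of a semismall map by inverting the intersection matrices of its fibers \cite{dCM1}. They also showed that refined intersection forms detect the summands of the decomposition theorem in general \cite{dCM2}, and Lemma \ref{lem:detect} is a variant of this. The idea of lifting projectors through a nil ideal goes back to Beilinson and Jannsen, and is used in the conditional proof of the conjecture in \cite{CH}.

Wildeshaus \cite{Wi} combined Kimura's nilpotence theorem with induction over strata for motives of abelian type, and Cavicchi--D\'eglise--Nagel \cite{CDN} treated families with Tate fibers. We make no assumption on the motives of the fibers. We show instead that the intersection form factors through abelian varieties.

\subsubsection{Group actions}
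The insight that the abelian part of $P$ governs the summands along a support is Ng\^o's \cite[Section 7]{Ngo}, and formula \eqref{factor} below can be read as a version for cycles of his freeness theorem. De Cataldo--Kim--Schnell \cite{dCKS} have recently constructed the group action and proved the support theorem for general Lagrangian fibrations. When $B$ is the only support, Ancona--Cavicchi--Laterveer--Sacc\`a \cite[Section 4]{ACLS} obtained the relative Lefschetz standard conjecture, and projectors modulo homological equivalence, by extending cycles from the generic fiber. We extend cycles in the same way from the generic point of every support.

\subsubsection{Idea of the proof}
Let $Z\subset B$ be irreducible of codimension $c$, and let $\nu:Y\to X$ be an equivariant resolution of the reduced fibers over a dense open subset of $Z$. A correspondence supported over $Z$ generically has the form $\nu_*\circ s\circ\nu^*$. Products of such correspondences are therefore controlled by the single class
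\[
\kappa=\nu^*\circ\nu_*.
\]
On the geometric generic fiber of $Y\times_ZY$, this is a $P$-invariant class of dimension $d_f-c$. By Definition \ref{def}, every orbit has dimension at least $d_f-c$. This forces $\kappa$ to be algebraically equivalent to a combination of closed orbits. Both the construction of projectors and the proof of nilpotence along $Z$ then reduce to abelian varieties, and Noetherian induction on $B$ finishes the proof.

\section{Higgs bundles and correspondences}

This section checks Definition \ref{def} for the Hitchin system and collects the general results that we need.

\subsection{Spectral curves}

The following is proved in \cite[Sections 2 and 3]{dCHM}. We include the short arguments for conditions (a) and (b).

\begin{prop}\label{prop:hitchin}
The Hitchin system is a $\delta$-regular fibration.
\end{prop}

\begin{proof}
The variety $M_{n,d}$ is irreducible, nonsingular, and quasi-projective, and $f$ is proper and flat with $d_f=\dim B$. A Higgs bundle over a geometric point $b$ of $B$ is a sheaf $\CF$ on the spectral curve $C_b\subset T^*\Sigma$, with full support. The groups $P_b=\Pic^0(C_b)$ of line bundles of degree $0$ on every component form a smooth separated group scheme of finite type, which acts on $M_{n,d}$ by tensor product. For these facts see \cite[Section 2]{dCHM} and \cite[Section~4]{CL}. If $\rho:\widetilde C_b\to C_b$ is the normalization of the reduced curve, then $\rho^*:P_b\to\Pic^0(\widetilde C_b)$ is surjective with affine kernel \cite[Section 9.2]{BLR}.

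Suppose that $\CM\in P_b$ fixes $\CF$. Then $\rho^*\CM$ fixes the vector bundle $\rho^*\CF/\mathrm{torsion}$, whose rank on each component lies between $1$ and $n$. Taking determinants shows that $\rho^*\CM$ is $n!$-torsion. Hence the stabilizer of $\CF$ is affine.

For (b) we need $\dim Z\leq h^0(\widetilde C_b,\omega_{\widetilde C_b})$ for general $b\in Z$. Over a nonsingular dense open subset of $Z$, the curves $\widetilde C_b$ form a smooth family mapping to $T^*\Sigma$, and the multiplicities of the components are locally constant. Pull the symplectic form back to this family and contract it with local lifts of a vector $v\in T_bZ$. The restriction to $\widetilde C_b$ does not depend on the lifts, because $\widetilde C_b$ is a curve. This defines a linear map
\[
T_bZ\to H^0(\widetilde C_b,\omega_{\widetilde C_b}).
\]
Near a general point of a component, the family is the graph of an eigenvalue $\lambda(x,b)\,dx$, where $x$ is a coordinate on $\Sigma$, and the image of $v$ is $\pm\partial_v\lambda\,dx$. If this image is zero, then $\partial_v$ kills all the eigenvalues, hence the characteristic polynomial, and so $v=0$.
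\end{proof}

\subsection{Relative correspondences}\label{sec:corr}

We follow \cite[Section 2]{CH}. For nonsingular varieties $V,V'$ projective over $B$, set
\[
\Corr_B^k(V,V')=\Chow_{\dim V'-k}(V\times_BV').
\]
Composition is $\beta\circ\alpha=p_{13*}\Delta_{V'}^!(\alpha\times\beta)$, and we often write it as $\beta\alpha$. A correspondence of degree $k$ induces, functorially, a morphism of degree $2k$ between the direct images of $\BQ_V$ and $\BQ_{V'}$ in $D^{\mathrm b}_{\mathrm c}(B)$, a category in which idempotents split. These constructions commute with restriction to open subsets of $B$. The graph of a $B$-morphism $\nu:V\to V'$ gives correspondences $\nu^*$ and $\nu_*$. They induce the pullback and its Verdier dual, and
\begin{equation}\label{push}
(\nu\times\nu)_*s=\nu_*\circ s\circ\nu^*\qquad\text{for } s\in\Corr_B^*(V,V).
\end{equation}

A correspondence is \emph{supported over} a closed subset $S\subset B$ if it is pushed forward from the preimage of $S$, or equivalently if it vanishes over $B\setminus S$. Refined Gysin maps commute with proper pushforward. So if $\alpha$ and $\beta$ are supported over $S$ and $S'$, then $\beta\alpha$ is supported over $S\cap S'$.

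Finally, every morphism $\CH^i\to\CH^j$ sends $\CH^i_Z$ to $\CH^j_Z$. A morphism $\CH^i_Z\to\CH^j_Z$ is determined by its restriction to any Zariski open subset meeting $Z$.

\subsection{Four classical results}\label{sec:classical}

In the first three statements the ground field is algebraically closed of characteristic $0$, and $H^*$ is $\ell$-adic cohomology with Tate twists omitted.

\begin{enumerate}
\item[(F1)] (Lieberman; see \cite[Appendix to Section 2]{Kl}.) On an abelian variety $A$ of dimension~$a$, the projections $H^*(A)\to H^j(A)$ are induced by correspondences. So is the inverse of $\theta^i:H^{a-i}(A)\to H^{a+i}(A)$ for an ample class $\theta$.
\item[(F2)] (Kimura \cite[Proposition 7.5 and Example 9.1]{Ki}.) On a finite disjoint union of copies of an abelian variety, a self-correspondence of degree $0$ which acts as zero on cohomology is nilpotent modulo rational equivalence.
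\item[(F3)] (Voevodsky \cite{Voe}, Voisin \cite{Voi}.) On a nonsingular projective variety, an algebraically trivial self-correspondence of degree $0$ is nilpotent modulo rational equivalence.
\item[(F4)] (Deligne \cite[Proposition 8.2.7]{De}.) Let $\widetilde V\to V\to W$ be morphisms of complex varieties, with $\widetilde V$ nonsingular and proper, $V$ proper, $W$ nonsingular, and $\widetilde V\to V$ surjective. A class in $H^*(W,\BQ)$ vanishes on $V$ if and only if it vanishes on $\widetilde V$.
\end{enumerate}

\section{Invariant cycles}\label{sec:inv}

This section concerns a single fiber. We work over an algebraically closed field of characteristic $0$, and fix a connected commutative algebraic group $G$ with Chevalley decomposition
\[
0\to L\to G\xrightarrow{\pi}A\to 0.
\]
Here $A$ is an abelian variety, of dimension $a$ say, and $L$ is a product of copies of $\BG_a$ and $\BG_m$. By a \emph{$G$-variety} we mean a nonsingular projective variety $W$ on which $G$ acts with affine stabilizers. A class $\gamma\in\Chow_*(W)$ is \emph{invariant} if
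\[
\act^*\gamma=\pr^*\gamma\in\Chow_*(G\times W),
\]
where $\act$ is the action and $\pr$ is the projection. We write $\sim$ for algebraic equivalence. It is preserved by pullback, proper pushforward, and composition of correspondences \cite[Section~10.3]{Fu}.

\subsection{Closed orbits}

Let $W$ be a connected $G$-variety. By Borel's theorem $L$ has a fixed point. For any such point $w\in W$ we have the orbit map
\[
\iota:A\to W,\qquad \iota(\pi(t))=tw.
\]
It is finite, because the stabilizer of $w$ is affine. The following lemma is a form of the Nishi--Matsumura theorem; see \cite{Br}.

\begin{lem}\label{lem:alb}
There are an integer $N\geq 1$ and a morphism $\phi:W\to A$ such that $\phi(w)=0$ and $\phi(tx)=\phi(x)+N\pi(t)$ for $t\in G$, $x\in W$. In particular $\phi\circ\iota=[N]$.
\end{lem}

\begin{proof}
Let $\CM$ be an ample line bundle on $W$. As $\iota^*\CM$ is ample, the bundles $\iota^*(t^*\CM\otimes\CM^{-1})$ with $t\in G$ exhaust $\Pic^0(A)$. Thus $\iota^*:\Pic^0(W)\to\Pic^0(A)$ is surjective, and dually $A\to\Alb(W)$ has finite kernel. By Poincar\'e reducibility there is a homomorphism $\Alb(W)\to A$ whose composition with $A\to\Alb(W)$ is $[N]$ for some $N\geq 1$. Let $\phi$ be its composition with the Albanese map based at $w$. By the rigidity lemma $\phi(tx)-\phi(x)$ does not depend on $x$, and at $x=w$ it equals $N\pi(t)$.
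\end{proof}

\begin{prop}\label{prop:orbit}
Let $\gamma\in\Chow_r(W)$ be invariant. If $r<a$, then $\gamma\sim 0$. If $r=a$, then $\gamma\sim m\cdot\iota_*[A]$ for some $m\in\BQ$.
\end{prop}

\begin{proof}
The connected component of $(w,0)$ in
\[
\{(x,y)\in W\times A\mid\phi(x)=Ny\}
\]
is a finite \'etale equivariant cover of $W$. It suffices to treat the pullback of $\gamma$ to this cover and then push forward. Replacing $W$ by the cover and $\phi$ by the second projection, we may assume that $N=1$.

Set $F=\phi^{-1}(0)$. The map
\[
\mu:G\times F\to W,\qquad (t,x)\mapsto tx,
\]
is the base change along $\phi$ of the $L$-torsor $\pi:G\to A$. In particular $F$ is nonsingular and connected, of codimension $a$ in $W$. Restricting the invariance relation to $G\times F$ gives
\[
\mu^*\gamma=[G]\times\gamma|_F,\qquad \gamma|_F\in\Chow_{r-a}(F).
\]
If $r<a$, then $\gamma|_F=0$, and we put $m=0$. If $r=a$, then $\gamma|_F\sim m[w]$ with $m=\deg\gamma|_F$. Since $\mu^*\iota_*[A]=[G\times\{w\}]$, in both cases
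\[
\mu^*(\gamma-m\cdot\iota_*[A])\sim 0.
\]

It remains to see that $\mu^*$ is injective modulo algebraic equivalence. The group $G$ is a fiber product over $A$ of extensions of $A$ by $\BG_a$ or $\BG_m$. The line bundle attached to an extension by $\BG_m$ is translation invariant, so it lies in $\Pic^0(A)$. Hence $\mu$ is a composition of torsors $E\to V$ over nonsingular varieties, each of which is a $\BG_a$-torsor or the $\BG_m$-torsor of an algebraically trivial line bundle.

For such a torsor, let $\overline E\to V$ be the associated $\BP^1$-bundle. The boundary $\overline E\setminus E$ consists of the section at infinity and, for $\BG_m$, the disjoint zero section. The normal bundle $\mathcal N$ of the section at infinity is algebraically trivial. Suppose that a class $\xi$ on $V$ becomes algebraically trivial on $E$. By the localization sequence modulo algebraic equivalence \cite[Example 10.3.4]{Fu}, its pullback to $\overline E$ is algebraically equivalent to a cycle on the boundary. Restricting to the section at infinity, we find $\xi\sim c_1(\mathcal N)\cap\xi'$ for some class $\xi'$ on $V$. Thus $\xi\sim 0$.
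\end{proof}

\subsection{Invariant correspondences}

\begin{cor}\label{cor:fiber}
Let $Y$ be a $G$-variety, and let $\kappa\in\Corr^c(Y,Y)=\Chow_{\dim Y-c}(Y\times Y)$ be invariant for the diagonal action. Assume that $\dim Y-c\leq a$.
\begin{enumerate}
\item[(a)] For each $j$ there is $s\in\Corr^{-c}(Y,Y)$ such that $\kappa s\kappa$ acts as $\kappa$ on $H^j(Y)$ and as zero in all other degrees.
\item[(b)] If $s\in\Corr^{-c}(Y,Y)$ and $\kappa s\kappa$ acts as zero on $H^*(Y)$, then $\kappa s$ is nilpotent.
\end{enumerate}
\end{cor}

\begin{proof}
If $\dim Y-c<a$, then $\kappa\sim 0$ by Proposition \ref{prop:orbit}. In this case (a) holds with $s=0$, and (b) follows from (F3). So assume that $\dim Y-c=a$.

Choose an $L$-fixed point $w_u$ in each connected component $Y_u$ of $Y$. Let $A'$ be the disjoint union of one copy of $A$ for each $u$. The orbit maps $\iota_u$ and the maps of Lemma \ref{lem:alb}, rescaled to have the same $N$, give morphisms
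\[
A'\xrightarrow{\iota}Y\xrightarrow{\phi}A',\qquad\phi\circ\iota=[N].
\]
Proposition \ref{prop:orbit}, applied to $Y_u\times Y_v$ and the point $(w_u,w_v)$, shows that
\[
\kappa\sim\sum_{u,v}m_{vu}\,(\iota_u,\iota_v)_*[A],\qquad m_{vu}\in\BQ.
\]
We regard the matrix $\sm=(m_{vu})$ as the self-correspondence of $A'$ with entries $m_{vu}[\Delta_A]$. The relation then reads
\begin{equation}\label{factor}
\kappa\sim\kappa_0:=\iota_*\circ\sm\circ\iota^*.
\end{equation}

For (a), choose a rational matrix $\sm'$ with $\sm\sm'\sm=\sm$. By (F1) there is a correspondence $\pi_j$ inducing the projection to $H^j(A')$. Set
\[
s=N^{-2a}\,\phi^*\,\sm'\,\pi_j\,\phi_*.
\]
On $H^j(A')$ we have $[N]^*=N^j$ and $[N]_*=N^{2a-j}$. Hence, as operators on cohomology,
\[
\kappa s\kappa=N^{-2a}\,\iota_*\,\sm\,[N]^*\,\sm'\,\pi_j\,[N]_*\,\sm\,\iota^*=\iota_*\,\sm\,\pi_j\,\iota^*.
\]
This is $\kappa$ on $H^j(Y)$ and zero in the other degrees.

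For (b), set $e=\sm\,\iota^*s\,\iota_*\in\Corr^0(A',A')$. Then $e^3=\sm\,\iota^*s\,(\kappa_0s\kappa_0)\,s\,\iota_*$ acts as zero on cohomology, so $e^l=0$ for some $l$ by (F2). Therefore
\[
(\kappa s)^{l+1}\sim(\kappa_0s)^{l+1}=\iota_*\,e^l\,\sm\,\iota^*s=0,
\]
and $\kappa s$ is nilpotent by (F3).
\end{proof}

\section{Intersection forms and projectors}

Let $f:X\to B$ be a $\delta$-regular fibration and let $R=\Corr^0_B(X,X)$. We first apply Section~\ref{sec:inv} at the generic point of one subvariety of $B$, and then deduce the theorems by induction.

\subsection{The intersection form}\label{sec:form}

Fix an irreducible closed subset $Z\subset B$ of codimension $c\geq 0$, with generic point $\eta$ and geometric generic point $\bar\eta$. To \emph{shrink} $B$ means to replace it by a Zariski open subset meeting $Z$.

The smooth group $P_\eta$ acts on the reduced fiber $(X_\eta)_{\mathrm{red}}$, which has pure dimension $d_f$. The action lifts to the functorial resolution $Y_\eta$ of this fiber \cite[Theorem 3.36 and 3.9.1]{Ko}. After shrinking $B$, we may assume that $Z$ is nonsingular and that $Y_\eta$ extends to a smooth projective morphism $p:Y\to Z$ with an action of $P$, together with an equivariant $B$-morphism
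\[
\nu:Y\to X,\qquad \nu(Y)=f^{-1}(Z).
\]
Stabilizers on $Y$ are closed subgroups of stabilizers on $X$, so they are affine. We define
\[
\kappa:=\nu^*\circ\nu_*\in\Corr_B^c(Y,Y).
\]

\begin{lem}\label{lem:inv}
The class $\kappa_{\bar\eta}\in\Chow_{d_f-c}(Y_{\bar\eta}\times Y_{\bar\eta})$ is invariant under $P_{\bar\eta}$.
\end{lem}

\begin{proof}
Let $\nu_P:Y_P\to X_P$ be the base change of $\nu$ along the smooth morphism $P\to B$. It is a morphism of nonsingular varieties over $P$. Refined Gysin maps and proper pushforward commute with flat base change \cite[Proposition 1.7 and Theorem 6.2]{Fu}, so
\[
\nu_P^*\circ\nu_{P*}=\pr^*\kappa\in\Chow_*(P\times_BY\times_BY).
\]
The formula $\tau(t,x)=(t,tx)$ defines automorphisms of $X_P$ and $Y_P$ over $P$ which commute with $\nu_P$. Hence $\tau\times\tau$ preserves $\nu_P^*\circ\nu_{P*}$. Since $\pr\circ(\tau\times\tau)=\act$, we obtain $\act^*\kappa=\pr^*\kappa$. Now restrict to $\bar\eta$.
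\end{proof}

By this lemma and Definition \ref{def}(b), Corollary \ref{cor:fiber} applies to $G=P_{\bar\eta}$ and $\kappa_{\bar\eta}$.

\subsection{Perverse cohomology}

Shrink $B$ so that it is affine and $\CH^i_Z=\CL^i[\dim Z]$ for local systems $\CL^i$ on $Z$. The perverse cohomology sheaves of $Rp_*\BQ_Y$ are also shifted local systems on $Z$. They admit no nonzero maps to or from $\CH^i_{Z'}$ for $Z'\neq Z$. Thus, on perverse cohomology, $\kappa$ factors as
\begin{equation}\label{detect}
R^{i-c}p_*\BQ_Y\xrightarrow{~\nu_*~}\CL^i\xrightarrow{~\nu^*~}R^{i+c}p_*\BQ_Y.
\end{equation}

\begin{lem}\label{lem:detect}
In \eqref{detect}, the map $\nu_*$ is surjective and the map $\nu^*$ is injective.
\end{lem}

\begin{proof}
Verdier duality preserves supports and exchanges $\nu_*$ for the index $i$ with $\nu^*$ for the index $2d_f-i$. So it suffices to prove that $\nu^*$ is injective, and we may check this at one point of $Z$.

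Choose a morphism $B\to\BA^{\dim Z}$ which is generically finite on $Z$, and let $T$ be a general fiber. Then $T\cap Z$ is finite and nonempty, and $X_T=f^{-1}(T)$ is nonsingular by generic smoothness. Removing finitely many points from $T$, we arrange that $T\cap Z=\{b\}$.

By the decomposition theorem, $\CL^i[-i-c]$ is a direct summand of $Rf_*\BQ_X$. Its restriction to $T$ is supported at $b$. By proper base change, $\CL^i_b$ is therefore a subspace of $H^{i+c}(X_T,\BQ)$ which injects into $H^{i+c}(X_b,\BQ)$. By (F4), applied to $Y_b\to X_b\to X_T$, it also injects into $H^{i+c}(Y_b,\BQ)$. This injection is the stalk of $\nu^*$ at $b$.
\end{proof}

\subsection{Cycles along a subvariety}

In the next statement $B$ is the original base. We shrink it only during the proof.

\begin{prop}\label{prop:local}
Let $Z\subset B$ be irreducible and closed.
\begin{enumerate}
\item[(a)] For each $i$ there is $\alpha\in R$, supported over $Z$, which acts as the identity on $\CH^i_Z$ and as zero on $\CH^{j}_Z$ for $j\neq i$.
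\item[(b)] Suppose that $\alpha\in R$ acts as zero on all the $\CH^i$, and is supported over a closed subset having $Z$ as an irreducible component. Then some power of $\alpha$ vanishes over an open subset meeting $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Section \ref{sec:form} and the usual facts on spreading out. Every class on $Y_\eta\times_\eta Y_\eta$ extends to $Y\times_ZY$. A class on $Y\times_ZY$ which vanishes over $\bar\eta$ vanishes after shrinking $B$, since we use rational coefficients. As $p$ is smooth and projective, restriction to $\bar\eta$ respects composition, and a correspondence kills $R^jp_*\BQ_Y$ if and only if it kills $H^j(Y_{\bar\eta})$.

(a) Take $s$ over $\bar\eta$ as in Corollary \ref{cor:fiber}(a), for the degree $i-c$. The condition on $s$ is affine-linear, and it is Galois stable because $\kappa_{\bar\eta}$ is defined over $\eta$. Replacing $s$ by the average of its finitely many conjugates, we may assume that it is defined over $\eta$. Extend it to $s\in\Corr^{-c}_B(Y,Y)$ and put $\alpha=\nu_*s\,\nu^*$. Then
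\[
\nu^*\alpha\,\nu_*=\kappa s\kappa
\]
acts as $\nu^*\nu_*$ on $R^{i-c}p_*\BQ_Y$ and as zero in the other degrees. By Lemma \ref{lem:detect}, $\alpha$ is the identity on $\CL^i$ and zero on $\CL^j$ for $j\neq i$. By \eqref{push}, $\alpha$ is represented by a cycle lying over $Z$. The closure of this cycle over the original base has the required properties, by the last paragraph of Section \ref{sec:corr}.

(b) After shrinking $B$, the class $\alpha$ is supported over $Z$. The map $Y\times_ZY\to f^{-1}(Z)\times_Zf^{-1}(Z)$ is proper and surjective, hence surjective on rational Chow groups. By \eqref{push} we can write $\alpha=\nu_*s\,\nu^*$ with $s\in\Corr_B^{-c}(Y,Y)$. Now $\kappa s\kappa=\nu^*\alpha\,\nu_*$ acts as zero on perverse cohomology, that is, on every $R^jp_*\BQ_Y$. By Corollary \ref{cor:fiber}(b), $(\kappa s)^l$ vanishes over $\bar\eta$ for some $l$, and so it vanishes after shrinking $B$ again. Then
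\[
\alpha^{l+1}=\nu_*\,s\,(\kappa s)^l\,\nu^*=0.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorems \ref{thm1}, \ref{thm2}, and \ref{thm3}}

\subsubsection{Proof of Theorem \ref{thm2}(a)}
Let $\alpha\in R$ act as zero on all the $\CH^i$. Since $B$ is Noetherian, there is a minimal closed subset $S\subset B$ over which some positive power $\beta$ of $\alpha$ is supported. Suppose that $S$ is nonempty, and let $Z$ be one of its irreducible components. By Proposition \ref{prop:local}(b), some $\beta^l$ vanishes over an open subset $U$ meeting $Z$. Then $\beta^{l+1}=\beta^l\circ\beta$ is supported over $S\setminus U$, which contradicts minimality. Hence $S$ is empty and $\beta=0$. \qed

\subsubsection{Proof of Theorem \ref{thm2}(b)}
Let $\overline R$ be the image of the ring homomorphism
\[
R\to\prod_{i,Z}\mathrm{End}(\CH^i_Z),
\]
and let $\epsilon_{i,Z}$ be the identity of the factor indexed by $(i,Z)$. We show that $\epsilon_{i,Z}\in\overline R$ by induction on $\dim Z$. Let $\overline\alpha\in\overline R$ be the image of the class given by Proposition \ref{prop:local}(a). As that class is supported over $Z$, it kills $\CH^j_{Z'}$ whenever $Z'\not\subset Z$. Therefore
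\[
\epsilon_{i,Z}=\overline\alpha\cdot\Big(1-\sum_{j}\sum_{Z'\subsetneq Z}\epsilon_{j,Z'}\Big),
\]
which lies in $\overline R$ by induction.

By part (a), the kernel of $R\to\overline R$ is a nil ideal. A finite family of orthogonal idempotents lifts modulo a nil ideal to a family of orthogonal idempotents \cite[(21.25) and (21.28)]{La}. Let $\Fr_{i,Z}\in R$ be such lifts of the $\epsilon_{i,Z}$. The difference $[\Delta_{X/B}]-\sum\Fr_{i,Z}$ is both idempotent and nilpotent, so it is zero.

The $\Fr_{i,Z}$ thus split $Rf_*\BQ_X[\dim B]$ into the direct sum of their images. The image of $\Fr_{i,Z}$ has perverse cohomology $\CH^i_Z$ in degree $i$ and none in other degrees, so it is $\CH^i_Z[-i]$. \qed

\subsubsection{Proof of Theorem \ref{thm1}}
By Proposition \ref{prop:hitchin}, Theorem \ref{thm2} applies to $f:M_{n,d}\to B$. Take $\Fr_i=\sum_Z\Fr_{i,Z}$. \qed

\subsubsection{Proof of Theorem \ref{thm3}}
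Let $Z$ be a support. By Lemma \ref{lem:detect}, $\kappa_{\bar\eta}$ acts nontrivially on cohomology. So we are in the case $a=d_f-c$ of the proof of Corollary \ref{cor:fiber}, and we keep its notation. The map $\nu\circ\iota:A'\to X_{\bar\eta}$ is finite, since stabilizers are affine. Hence $\theta=\iota^*\nu^*\sigma$ is ample. By (F1), some $\Lambda\in\Corr^{-i}(A',A')$ inverts $\theta^i:H^{a-i}(A')\to H^{a+i}(A')$. Set
\[
s=N^{2i-2a}\,\phi^*\,\sm'\,\Lambda\,\phi_*.
\]
By \eqref{factor} and the projection formula, on $H^{a-i}(Y_{\bar\eta})$ we have
\[
\kappa\,s\,(\nu^*\sigma)^i\,\kappa=N^{2i-2a}\,\iota_*\,\sm\,[N]^*\,\sm'\,\Lambda\,[N]_*\,\theta^i\,\sm\,\iota^*=\kappa.
\]
Average and extend $s$ as in the proof of Proposition \ref{prop:local}(a), and let $\beta_Z\in\Corr^{-i}_B(X,X)$ extend $\nu_*s\,\nu^*$. The identity above says that $\nu^*\beta_Z\,\sigma^i\,\nu_*=\nu^*\nu_*$ on $R^{d_f-i-c}p_*\BQ_Y$. By Lemma \ref{lem:detect}, $\beta_Z\circ\sigma^i$ is the identity on $\CH_Z^{d_f-i}$. Hence the cycle $\sum_Z\beta_Z\circ\Fr_{d_f+i,Z}$ induces the inverse of $\sigma^i$. \qed

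\subsubsection{Remarks on uniqueness}\label{sec:unique}
Let $\Fr'_0,\dots,\Fr'_{2d_f}$ be any projectors as in Theorem \ref{thm1}, for example those of \cite{MSY2}. The class $u=\sum_i\Fr'_i\circ\Fr_i$ acts as the identity on every $\CH^i$, so it is invertible by Theorem \ref{thm2}(a). It satisfies $u\circ\Fr_i=\Fr'_i\circ u$. Thus all motivic decompositions of the Hitchin system are conjugate, and the projectors $u\circ\Fr_{i,Z}\circ u^{-1}$ refine the decomposition of \cite{MSY2} according to supports.

\end{document}
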